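\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\Vert #1\Vert}
\newcommand{\les}{\lesssim}
\newcommand{\Vr}{V_{\mathrm{reg}}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Anomalous decay for the wave--Schr\"odinger system]{Small data asymptotics and anomalous decay\\ for the wave--Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of solutions to the initial value problem for the wave--Schr\"odinger system on $\R^{1+3}$, for a small localized wave function and localized wave data of any size. We prove modified scattering and an asymptotic formula that is uniform across the light cone. For the physical sign of the coupling, the linear decay rate $t^{-3/2}$ fails in general. The true rate is $t^{-3/2+\gamma}$, where $\gamma$ is the real part of a resonance that depends on the solution. The proof uses a gauge covariant vector field method with a complex connection built from this resonance.
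\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns a Schr\"odinger wave function coupled to a massless scalar field on $\R^{1+3}$. Solutions with prescribed behavior at $t=\infty$ were constructed more than twenty years ago. To our knowledge, it has remained open how solutions of the initial value problem behave, even for small data. Theorems~\ref{thm:asy} and \ref{thm:rate} answer this question. For the physical sign of the coupling, typical small solutions decay more slowly than free ones, by a power of $t$, and are not among the solutions constructed from infinity.

The source of the difficulty is that part of the wave function travels at the speed of light, and so stays inside a singularity of the long range potential which it generates. To deal with this we adapt the method of Chae and Oh \cite{CO} for Chern--Simons equations, in which a long range potential is handled by gauge covariant vector fields and a gauge covariant ODE. In our problem the right connection is not supplied by the equations. It has to be constructed, and it is not unitary.

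We describe the system in Section~\ref{ss:sys} and the resonance in Section~\ref{ss:res}. The results are stated in Section~\ref{ss:main}. The ideas, the earlier work and the plan of the paper follow in Sections~\ref{ss:ideas}--\ref{ss:plan}.

\subsection{The wave--Schr\"odinger system}\label{ss:sys}
The unknowns are a complex function $u$ and a real function $A$, which solve
\begin{equation}\label{WS}\tag{WS}
i\partial_tu+\tfrac12\Delta u=Au,\qquad \Box A=-\kappa|u|^2,\qquad \Box=\partial_t^2-\Delta,\quad \kappa=\pm1 .
\end{equation}
The physical case is $\kappa=1$, the Yukawa coupling to a massless field. The system is autonomous, and we pose the data at $t=1$:
\[
(u,A,\partial_tA)|_{t=1}=(u_0,A_0,A_1).
\]
We measure them in the norms $\nr f_{\Sigma^k}=\nr f_{H^k}+\nr{\br x^kf}_{L^2}$. Define $w$, $V$ and $n$ by
\[
u(t,ty)=t^{-3/2}e^{it|y|^2/2}w(t,y),\qquad A(t,ty)=t^{-1}V(t,y),\qquad n=|w|^2 .
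\]
With $S=t\partial_t$ at fixed $y$, the Schr\"odinger equation becomes
\begin{equation}\label{eq:w}
(S+iV)w=\frac i{2t}\Delta w .
\end{equation}
The linear decay rate holds exactly when $w$ is bounded. Throughout the paper we write
\[
y=r\omega\quad(\omega\in\Sph),\qquad \eta=r-1,\qquad z=\sqrt t\,\eta,\qquad \tau=\log t .
\]

\subsection{A resonance at the light cone}\label{ss:res}
Near the light cone $\{\eta=0\}$, the Schr\"odinger equation will be modeled in each direction $\omega$ by $\partial_\tau\psi=\mathcal L\psi$, where
\[
\mathcal L=\tfrac i2\partial_z^2-\tfrac12z\partial_z-iU(z),\qquad U(z)=\beta\log|z|+\alpha\sgn z .
\]
For $\alpha=\beta=0$ we have $\mathcal L1=0$. The next proposition continues this to a solution of $\mathcal Le^P=\lambda e^P$.

\begin{proposition}\label{prop:res}
Let $\alpha,\beta\in\R$, with $\varrho=|\alpha|+|\beta|$ sufficiently small. There are $\lambda\in\C$ and $p\in H^1(\R)$, analytic in $(\alpha,\beta)$, such that
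\begin{equation}\label{eq:ric}
\tfrac i2(p'+p^2)-\tfrac12zp=\lambda+iU,\qquad |\lambda|+\br z^{3/4}|p(z)|\le C\varrho .
\end{equation}
The function $P(z)=\int_0^zp$ satisfies, for some constants $P_\pm=O(\varrho)$,
\begin{equation}\label{eq:P}
P(z)=-i\beta\log^2|z|-2(\lambda\pm i\alpha)\log|z|+P_\pm+O(\varrho|z|^{-3/2}),\qquad \pm z\ge1 .
\end{equation}
Moreover,
\begin{equation}\label{eq:relam}
\tfrac\pi4\beta-C\varrho^2\le\Re\lambda\le\tfrac\pi4\beta .
\end{equation}
\end{proposition}

Fix a smooth function $0\le\zeta(\eta)\le1$, supported in $\{|\eta|<\frac12\}$ and equal to $1$ for $|\eta|\le\frac14$. Suppose we are given small real functions $\alpha,\beta$ on $\Sph$ and a real function $\Vr$ on $\R^3$. Then $U,\lambda,p,P$ depend on $\omega$, and we set
\begin{equation}\label{eq:defs}
\begin{aligned}
V_*&=\zeta(\eta)U(\eta)+\Vr, &\qquad \gamma(\omega)&=\Re\lambda(\omega),\\
\Lambda&=\lambda\tau+\tfrac i4\beta\tau^2+P(z), & \Gamma_0&=\zeta(\eta)\Lambda-i\tau\Vr .
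\end{aligned}
\end{equation}

\subsection{Main theorems}\label{ss:main}

\begin{theorem}\label{thm:asy}
There is an integer $K_0$ such that for every $M\ge1$ the following holds with some $\eps_0(M)>0$ and $C=C(M)$. Let $u_0,A_0,A_1$ be Schwartz functions with
\begin{equation}\label{eq:data}
\nr{u_0}_{\Sigma^{K_0}}\le\eps\le\eps_0,\qquad \nr{A_0}_{\Sigma^{K_0}}+\nr{A_1}_{\Sigma^{K_0}}\le M .
\end{equation}
Then the solution of \eqref{WS} exists for all $t\ge1$. There are real functions $\alpha,\beta,\Vr$ and a complex function $b$, with
\begin{equation}\label{eq:sizes}
\nr{(\alpha,\beta)}_{C^2(\Sph)}+\nr{\Vr}_{C^{1/2}(\R^3)}\le C\eps^2,\qquad
\nr{\br y^2b}_{L^\infty}+\nr b_{C^{1/400}(\R^3)}\le C\eps,
\end{equation}
which have the following properties.
\begin{enumerate}
\item {\bf Uniform asymptotics.} For all $t\ge1$ and $y\in\R^3$,
\begin{equation}\label{eq:asy}
|w(t,y)-e^{\Gamma_0(t,y)}b(y)|\le C\eps\,t^{-1/200}\br y^{-2}.
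\end{equation}
\item {\bf Modified scattering.} There is $w_*\in L^2$ such that
\[
\nr{w(t)-e^{-iV_*\log t}w_*}_{L^2}\le C\eps\,t^{-1/200}.
\]
For $0<|\eta|\le\frac14$, $|w_*(y)|$ is comparable to $|\eta|^{-2\gamma(\omega)}|b(y)|$.
\item {\bf The field.} As $t\to\infty$,
\begin{equation}\label{eq:Vlim}
V(t)\to V_*\ \text{ in }L^2,\qquad V(t,\omega)=-\beta(\omega)\log t+O(1)\quad(\omega\in\Sph).
\end{equation}
The limit is the retarded potential of $|w_*|^2$:
\begin{equation}\label{eq:beta}
V_*=-\kappa\int_0^1\frac{\sin((1-\theta)|\nabla|)}{|\nabla|}\Big[\theta^{-3}|w_*|^2\Big(\frac\cdot\theta\Big)\Big]d\theta,
\qquad
\beta(\omega)=\frac\kappa{4\pi}\int_{\{v\cdot\omega=1\}}|w_*(v)|^2d\sigma(v).
\end{equation}
\end{enumerate}
\end{theorem}

On the light cone, \eqref{eq:asy} gives
\begin{equation}\label{eq:cone}
t^{3/2}|u(t,t\omega)|=t^{\gamma(\omega)}|b(\omega)|+O(\eps t^{-1/200}).
\end{equation}
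Let $\gamma_*=\sup\big(\{0\}\cup\{\gamma(\omega):\omega\in\Sph,\ b(\omega)\ne0\}\big)$, so that $0\le\gamma_*\le C\eps^2$. We denote by $\hat f$ the unitary Fourier transform of $f$.

\begin{theorem}\label{thm:rate}
In the setting of Theorem~\ref{thm:asy}, assume $u_0\ne0$. Then
\[
\nr{u(t)}_{L^\infty}\le C\eps\,t^{-3/2+\gamma_*},\qquad \lim_{t\to\infty}\frac{\log\nr{u(t)}_{L^\infty}}{\log t}=-\frac32+\gamma_* .
\]
\begin{enumerate}
\item If $\kappa=-1$, then $\gamma_*=0$.
\item Let $\kappa=1$. Fix Schwartz functions $f,g_0,g_1$ and $\omega\in\Sph$ with $\hat f(\omega)\ne0$, and consider the data $(af,ag_0,ag_1)$. For all sufficiently small $a>0$ we have $b(\omega)\ne0$ and
\[
\gamma_*\ge\gamma(\omega)=\frac{a^2}{16}\int_{\{\xi\cdot\omega=1\}}|\hat f(\xi)|^2d\sigma(\xi)+o(a^2)>0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For example, let $\kappa=1$, $u_0=ae^{-|x|^2/2}$ and $A_0=A_1=0$. The solution is radial, and $\nr{u(t)}_{L^\infty}$ is comparable to $t^{-3/2+\gamma_*}$ with $\gamma_*=\frac{\pi}{16e}a^2+o(a^2)$.
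\end{remark}

\begin{remark}\label{rem:range}
If $\gamma_*>0$, then $|w_*|$ tends to infinity along an open subset of the unit sphere. By the trace theorem, $w_*\notin H^s$ for any $s>\frac12$. Such a solution therefore lies outside the range of the modified wave operators of \cite{GV1,GV2,GV3,GV4,Sh}, whose asymptotic profiles belong at least to $H^1$.
\end{remark}

\begin{remark}
We have not optimized the exponent $1/200$, and the proof gives a very large $K_0$.
\end{remark}

\subsection{Main ideas}\label{ss:ideas}
This subsection is informal, and nothing in it is used in the proofs.

\subsubsection*{The problem of Cherenkov radiation}
A Schr\"odinger wave contains all velocities $v$. Those with $v\cdot\omega=1$ keep pace with a plane wave front moving in the direction $\omega$. Their fields add up coherently, and the retarded potential acquires the singularity $\beta\log|\eta|$ on the light cone. It also has a jump there. Equation \eqref{eq:w} resolves the length scale $t^{-1/2}$, and in the variable $z$ these two singularities look the same at all times. Their effect is small on each dyadic time interval, but it does not decay.

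\subsubsection*{Gauge covariant vector field method}
The Galilean vector field in the radial direction is, up to normalization, $\partial_z$. Its commutator with $\mathcal L$ contains $U'$, which is singular and does not decay in $\tau$. Following \cite{CO}, we replace it by a covariant derivative,
\[
\partial_z\quad\mapsto\quad\mathbf D=\partial_z-p(z).
\]
If $p$ solves \eqref{eq:ric}, then $\mathbf D\psi$ solves an equation in which $\psi$ itself does not appear, and an energy estimate shows that $\mathbf D\psi$ decays. Algebraically, this is a Darboux transformation. We construct $p$ by complex scaling, as in the theory of resonances \cite{AC}. The associated gauge transformation, essentially $e^{\Gamma_0}$, takes values in $\C\setminus\{0\}$ rather than in $\mathrm U(1)$. Its modulus carries the anomalous power of $t$.

\subsubsection*{Gauge covariant ODE method for decay}
As in \cite{CO}, the energy estimates give only weak decay bounds, and the sharp bound comes from an ODE along the rays $y=\text{const}$. Here the ODE says that $e^{-\Gamma_0}w$ is asymptotically constant. The term $t^{-1}\Delta w$ is not known to be small, so we derive the ODE after testing against wave packets, in the spirit of Ifrim and Tataru \cite{IT}.

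\subsubsection*{The structure of the potential}
We commute only with scaling, rotations and translations, as Klainerman and Sideris do in \cite{KS}. This reduces the wave equation to an ODE in $r$ with a regular singular point at $r=1$, from which we read off $\alpha$ and $\beta$.

\subsection{History of the problem and related results}
Global existence for \eqref{WS} with $\kappa=1$ is known for large data; see \cite{Ba,Ak}. Its scattering theory was developed by Ginibre and Velo \cite{GV1,GV2,GV3,GV4} and by Shimomura \cite{Sh}, and these are the works closest to ours. They prescribe an asymptotic state and construct a solution converging to it, with a logarithmic phase determined by the advanced potential. The unit sphere already plays a special role there: \cite{GV1} assumes that the profile vanishes near it, and the later papers remove this assumption. They do not determine the behavior of the solution with given Cauchy data.

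For the initial value problem, modified scattering with the linear decay rate is known for the Hartree equation \cite{HN}. Modified scattering is also known when a wave is coupled to a Klein--Gordon field \cite{IP,CL} or to a massive Dirac field \cite{Bo}, where matter moves more slowly than light. Small solutions of the three dimensional Zakharov system scatter \cite{HPS}, thanks to the derivatives on the source of the wave equation. Losses of decay caused by space-time resonances were studied at the bilinear level in \cite{BG}. A decay exponent that depends on the data occurs, by a different mechanism, for a cubic Schr\"odinger system on the line \cite{KMSU}.

The combination of covariant vector fields with a covariant ODE is taken from \cite{CO}, whose ODE argument builds on \cite{DFX,LS}. Covariant Galilean operators were used by Oh and Pusateri \cite{OP} for the Chern--Simons--Schr\"odinger equation.

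\subsection{Structure of the paper}\label{ss:plan}
\begin{itemize}
\item Section~\ref{s:setup} fixes notation.
\item Section~\ref{s:red} derives both theorems from an a priori estimate, Proposition~\ref{prop:main}.
\item Section~\ref{s:cov} constructs the connection and proves the covariant energy inequality and the ODE estimate.
\item Section~\ref{s:comm} contains the commutation relations and the linear bounds for the field.
\item Section~\ref{s:BA} proves Proposition~\ref{prop:main}.
\end{itemize}

\section{Setup and notation}\label{s:setup}

\subsection{Vector fields}
In the variables $(t,y)$ we use the seven vector fields
\[
S=t\partial_t,\qquad \Omega_{jk}=y_j\partial_{y_k}-y_k\partial_{y_j},\qquad X_j=t^{-1}\partial_{y_j}.
\]
In the variables $(t,x)$ they are $t\partial_t+x\cdot\nabla$, the rotations and $\partial_{x_j}$. We write $Z^I=X^{I_1}\Omega^{I_2}S^j$ and $|I|=|I_1|+|I_2|+j$. These fields span a Lie algebra, so any product of $k$ of them is a linear combination of the $Z^I$ with $|I|\le k$. The spherical Laplacian is $\Delta_\omega=\sum_{j<k}\Omega_{jk}^2$.

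We split $A=A^f+A^d$, where $A^f$ is the free wave with data $(A_0,A_1)$. Correspondingly, $V=V^f+V^d$.

\subsection{Norms and other conventions}\label{ss:conv}
We write $\nr\cdot_q$ for the norm of $L^q(\R^3)$, and
\[
[f]_t=\sup_y\br y^2\Big(t^{3/2}\int_{|y'-y|\le t^{-1/2}}|f(y')|^2dy'\Big)^{1/2}.
\]
The part of a ball of radius $t^{-1/2}$ in the shell $\{|\eta|\le\frac12\}$ subtends a solid angle $O(t^{-1})$. Hence, if $f_1$ is supported in this shell,
\begin{equation}\label{eq:shell}
[f_1+f_2]_t\les t^{1/4}\sup_\omega\nr{f_1(r\omega)}_{L^2(dr)}+\nr{\br y^2f_2}_\infty .
\end{equation}
Note that $t^{1/4}\nr\cdot_{L^2(dr)}=\nr\cdot_{L^2(dz)}$.

Let $K$ be a large multiple of $4$, and put $\delta=\frac1{4K(K+1)}$. The symbol $t^{c+}$ stands for $t^{c+C_0/K}$, where $C_0$ is a numerical constant independent of $K$. We fix $K$ so large that each of the finitely many losses $C_0/K$ below is at most $10^{-4}$. Then $K_0$ is chosen large in terms of $K$, and $\eps_0$ small in terms of $K$ and $M$. Implicit constants may depend on $K$ and $M$, but not on $\eps$ or on the length of the time interval.

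\section{Reduction to the main a priori estimate}\label{s:red}

\subsection{Local theory}
\begin{lemma}\label{lem:loc}
For Schwartz data, \eqref{WS} has a unique maximal solution $u,A\in C^\infty([1,T_{\max});\mathcal S)$, and $\nr u_2$ is conserved. If $T_{\max}<\infty$, then $\nr{u(t)}_\infty$ is unbounded. On compact time intervals the solution depends smoothly on the data in each $\Sigma^k$, $k\ge2$.

Given $k$, assume \eqref{eq:data} with $K_0$ large and $\eps_0$ small. Then $T_{\max}>2$, and
\[
\nr{\partial_t^ju}_{\Sigma^k}\les\eps,\qquad\nr{\partial_t^jA^d}_{\Sigma^k}\les\eps^2\qquad(j\le k,\ 1\le t\le2).
\]
\end{lemma}
\begin{proof}
For $k\ge2$, the operators $e^{it\Delta/2}$, $\cos(t|\nabla|)$ and $|\nabla|^{-1}\sin(t|\nabla|)$ are bounded on $\Sigma^k\subset L^\infty$, locally uniformly in $t$. Also $\nr{fg}_{\Sigma^k}\les\nr f_\infty\nr g_{\Sigma^k}+\nr f_{\Sigma^k}\nr g_\infty$, and $\nr{A^d(t)}_\infty\le\int_1^t(t-s)\nr{u(s)}_\infty^2ds$. The claims follow by Picard iteration and Gronwall's inequality, the time derivatives being computed from the equations.
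\end{proof}
We use the last assertion with $k=K+20$, which fixes $K_0$.

\subsection{The main a priori estimate}
\begin{proposition}\label{prop:main}
Assume \eqref{eq:data}. Let $2\le T\le\infty$, suppose that the solution exists for all finite $t\in[1,T]$, and suppose that
\begin{equation}\label{eq:BA}
\mu:=\eps+\sup_{1\le t\le T}t^{-\delta}\nr{\br y^2w(t)}_\infty\le\eps^{1/2}.
\end{equation}
Then $\mu\les\eps$. If $T=\infty$, there are $\alpha,\beta,\Vr,b$ satisfying \eqref{eq:sizes}, \eqref{eq:asy} and \eqref{eq:Vlim}.
\end{proposition}

We will need Kirchhoff's formula in the variables $(t,y)$. Let $\mathcal C_\theta(y)$ be the sphere $\{v:|\theta v-y|=1-\theta\}$. If $\Box F=t^{-3}H(t,x/t)$ and $F$ has zero data at $t=1$, the substitution $(s,x')=(\theta t,\theta tv)$ in the retarded integral gives
\begin{equation}\label{eq:kir}
tF(t,ty)=\frac1{4\pi}\int_{1/t}^1\Big(\int_{\mathcal C_\theta(y)}H(\theta t,v)\,d\sigma(v)\Big)\frac{d\theta}{\theta(1-\theta)} .
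\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:asy} assuming Propositions~\ref{prop:res} and \ref{prop:main}]
The quantity $\mu$ is continuous in $T<T_{\max}$ and is $O(\eps)$ for $T=2$. By Proposition~\ref{prop:main} it never reaches $\eps^{1/2}$. Hence $T_{\max}=\infty$, and the proposition applies with $T=\infty$. It remains to prove part (2) and \eqref{eq:beta}.

By \eqref{eq:P} we have $\Re P=-2\gamma\log\br z+O(\eps^2)$, so that
\begin{equation}\label{eq:mod}
|e^\Lambda|\simeq(\eta^2+t^{-1})^{-\gamma(\omega)} .
\end{equation}
Insert $\log|z|=\log|\eta|+\tau/2$ in \eqref{eq:P}. For $|z|\ge1$ and $\pm=\sgn\eta$, this gives
\[
\Lambda=-i\tau U(\eta)+\Lambda_*+O(\eps^2|z|^{-3/2}),\qquad
\Lambda_*:=-i\beta\log^2|\eta|-2(\lambda\pm i\alpha)\log|\eta|+P_\pm .
\]
Put $w_*=e^{\zeta\Lambda_*}b$. This function has the asserted size near $\Sph$ and is continuous off $\Sph$. By \eqref{eq:asy}, $n(t)\to|w_*|^2$ locally uniformly off $\Sph$. Since $\gamma=O(\eps^2)$, we also have
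\begin{equation}\label{eq:dom}
|w|+|e^{\Gamma_0}b|+|w_*|\les\eps\br y^{-2}(1+|\eta|^{-1/8}).
\end{equation}
The difference $e^{\Gamma_0}b-e^{-i\tau V_*}w_*$ is supported in $\{|\eta|\le\frac12\}$ and is $O(\eps|\eta|^{-1/8}\br z^{-3/2})$. Its $L^2$ norm is thus $O(\eps t^{-3/16})$, which proves part (2).

By Duhamel's formula and scaling,
\[
V^d(t)=-\kappa\int_{1/t}^1\frac{\sin((1-\theta)|\nabla|)}{|\nabla|}\Big[\theta^{-3}n\Big(\theta t,\frac\cdot\theta\Big)\Big]d\theta .
\]
The multiplier has norm at most $1$ on $L^1$, and $n(s)\to|w_*|^2$ in $L^1$. Moreover $V^f\to0$ in $L^2$, by \eqref{eq:free} below. This proves the first formula in \eqref{eq:beta}.

For the second formula, put $\mathcal I(\theta,s)=\int_{\mathcal C_\theta(\omega)}n(s)\,d\sigma$. The sphere $\mathcal C_\theta(\omega)$ passes through $\omega$, lies in $\{v\cdot\omega\ge1\}$, and converges to the plane $\{v\cdot\omega=1\}$ as $\theta\to0$. Parametrize it by $\rho=|v-\omega|\le2(1-\theta)/\theta$ and the angle $\phi$ about the axis $\R\omega$. Then $d\sigma=\rho\,d\rho\,d\phi$ and $|v|^2-1\ge\rho^2$. By \eqref{eq:dom}, $n\les\eps^2\br\rho^{-4}(1+\rho^{-1/2})$ on this sphere. Hence $\mathcal I\les\eps^2(1-\theta)^{3/2}$, and by dominated convergence
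\[
\mathcal I(\theta,s)\to\mathcal I_*:=\int_{\{v\cdot\omega=1\}}|w_*|^2d\sigma\qquad\text{as }(\theta,s)\to(0,\infty).
\]
Now \eqref{eq:kir} gives $V^d(t,\omega)=-\frac\kappa{4\pi}(\mathcal I_*+o(1))\log t$. Since $V^f$ is bounded, comparison with \eqref{eq:Vlim} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
For the upper bound it suffices to estimate $e^{\Gamma_0}b$ in $\{|\eta|\le\frac12\}$. If $b(\omega)\ne0$, then $\gamma(\omega)\le\gamma_*$, and $|e^{\Gamma_0}|\les t^{\gamma_*}$ by \eqref{eq:mod}. If $b(\omega)=0$, then $|b(r\omega)|\les\eps|\eta|^{1/400}$, and so $|e^{\Gamma_0}b|\les\eps$ because $\gamma=O(\eps^2)$.

When $\gamma_*>0$, the matching lower bound for the limit follows from \eqref{eq:cone}. When $\gamma_*=0$, it follows from $\nr{w_*}_2=\nr{u_0}_2>0$, which gives $\liminf\nr{w(t)}_\infty>0$. If $\kappa=-1$, then $\beta\le0$ by \eqref{eq:beta}, so $\gamma\le0$ by \eqref{eq:relam}. This proves (1).

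For (2) we may take $M=1$ and $\eps=a\nr f_{\Sigma^{K_0}}$. Let $w^0$ be the profile of the free solution $e^{it\Delta/2}f_0$, where $f_0=e^{-i\Delta/2}f$. Then $w^0(t)$ is $i^{-3/2}$ times the Fourier transform of $e^{i|x|^2/2t}f_0$. It converges in $\mathcal S$ to a function $b^0$ with $|b^0|=|\hat f|$.

For fixed $t$ and $a\to0$, we have $w(t)/a\to w^0(t)$ uniformly by Lemma~\ref{lem:loc}, and $\Gamma_0(t)\to0$ uniformly. By \eqref{eq:asy},
\[
\limsup_{a\to0}\nr{b/a-w^0(t)}_\infty\les t^{-1/200}\qquad\text{for every }t .
\]
Thus $b/a\to b^0$ uniformly. In particular $b(\omega)\ne0$ for small $a$, and $|w_*|/a\to|\hat f|$ off $\Sph$. By \eqref{eq:beta}, \eqref{eq:dom} and dominated convergence on the plane,
\[
a^{-2}\beta(\omega)\to\frac1{4\pi}\int_{\{\xi\cdot\omega=1\}}|\hat f|^2d\sigma .
\]
The limit is positive because the plane contains $\omega$. Finally, $\gamma=\frac\pi4\beta+O(a^4)$ by \eqref{eq:relam}.
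\end{proof}

\section{Gauge covariant vector field method}\label{s:cov}

\subsection{Construction of the connection}
\begin{proof}[Proof of Proposition~\ref{prop:res}]
We look for $p$ in the form $p(\pm z)=\pm p_\pm(z)$, $z>0$. The equation in \eqref{eq:ric} and the continuity of $p$ become
\[
p_\pm'+izp_\pm=2\beta\log z+2(\pm\alpha-i\lambda)-p_\pm^2,\qquad p_+(0)+p_-(0)=0 .
\]
Let $\mathcal D=\{z\ne0:-\frac\pi8<\arg z<\frac{3\pi}8\}$. For $z\in\mathcal D$ and $\rho\ge0$, the number $z^2+2i\rho$ has a square root $s\in\mathcal D$, and $|s|^2\simeq|z|^2+\rho$. For $F$ holomorphic in $\mathcal D$, put
\[
\mathcal TF(z)=-i\int_0^\infty e^{-\rho}\frac{F(s)}s\,d\rho=-\int_z^{\infty e^{i\pi/4}}e^{i(s^2-z^2)/2}F(s)\,ds .
\]
Let $\mathcal X$ be the Banach space of functions holomorphic in $\mathcal D$ and continuous at $0$, with the norm $\sup\br z^{3/4}|q(z)|$. If $|F(s)|\le|s|^{1/4}+|s|^{-1/4}$, the first formula shows that $\nr{\mathcal TF}_{\mathcal X}\les1$. The second shows that $(\mathcal TF)'+iz\mathcal TF=F$.

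By the implicit function theorem, the equation
\[
q=\mathcal T(2\beta\log z+2c-q^2)
\]
has a solution $q(\cdot\,;\beta,c)\in\mathcal X$, analytic in $(\beta,c)$ near $0\in\C^2$ and vanishing there. Since $\partial_cq(0;0,0)=2\,\mathcal T1(0)\ne0$, the equation
\[
q(0;\beta,\alpha-i\lambda)+q(0;\beta,-\alpha-i\lambda)=0
\]
defines an analytic function $\lambda(\alpha,\beta)$ with $\lambda(0,0)=0$. Taking $p_\pm=q(\cdot\,;\beta,\pm\alpha-i\lambda)$, we obtain \eqref{eq:ric}.

Cauchy's estimates for $|z|\ge1$, and the equation for $|z|\le1$, give
\begin{equation}\label{eq:pder}
|p^{(k)}|\les_k\varrho|z|^{-3/4-k}\quad(|z|\ge1),\qquad p'=2U+O(\varrho)\quad(|z|\le1).
\end{equation}
In particular $p\in H^1$. The equation also gives
\begin{equation}\label{eq:zp}
zp=-2\lambda-2iU+O(\varrho|z|^{-3/2})\qquad(|z|\ge1),
\end{equation}
and \eqref{eq:P} follows by integration.

To prove \eqref{eq:relam}, define $\Phi(\pm x)=\exp\int_0^{e^{i\pi/4}x}p_\pm$ for $x\ge0$. Then $\Phi\in C^1(\R)\cap H^2_{\rm loc}$ and $|\Phi'|\les\varrho|\Phi|$. Since $\log(e^{i\pi/4}x)=\log x+\frac{i\pi}4$, we have
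\[
\tfrac12\Phi''-\tfrac12x\Phi'=\big(\lambda-\tfrac\pi4\beta+iU(x)\big)\Phi .
\]
Multiply by $\bar\Phi e^{-x^2/2}$, integrate and take real parts. The result is
\[
\big(\tfrac\pi4\beta-\Re\lambda\big)\int|\Phi|^2e^{-x^2/2}dx=\tfrac12\int|\Phi'|^2e^{-x^2/2}dx,
\]
which implies \eqref{eq:relam}.
\end{proof}

We record some consequences of the proof. The function $zp$ is $C^1$, and $zp''=2\beta-z(izp+p^2)'$ for $z\ne0$. Together with \eqref{eq:pder} and \eqref{eq:zp}, this gives
\begin{equation}\label{eq:pmore}
\begin{gathered}
|P|+|zp|\les\log^2(2+|z|),\qquad |p|+|(zp)'|\les1,\\
|p'|+|(zp)''|\les1+\mathbf 1_{\{|z|\le1\}}\big|\log|z|\big| .
\end{gathered}
\end{equation}
These bounds hold for small complex $(\alpha,\beta)$ as well. By Cauchy's estimates they therefore hold for all derivatives in $(\alpha,\beta)$. For real $(\alpha,\beta)$ the function $U$ is real, so \eqref{eq:pder} yields
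\begin{equation}\label{eq:imp}
\nr{\Im p'}_{L^\infty}\les\varrho .
\end{equation}

\subsection{A covariant energy inequality}
Fix a smooth even function $\vartheta_0\ge0$, supported in $(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$. Put $L=e^{\tau/10}$ and $\vartheta=\vartheta_0(z/L)$. Recall that $\mathbf D=\partial_z-p$.

\begin{proposition}\label{prop:en}
Let $\varrho$ be sufficiently small, and let $\psi(\tau,z)$ be smooth for $|z|\le2L$ and $\tau$ in a subinterval of $[0,\infty)$. Put
\[
F=(\partial_\tau-\mathcal L)\psi,\qquad Y=\nr{\vartheta\,\mathbf D\psi}_{L^2(dz)},\qquad B=\sup_{|z|\le2L}(|\psi|+|\psi'|+|\psi''|).
\]
Then
\[
\frac d{d\tau}Y^2+\frac14Y^2\les L^{-1}B^2+L^{1/2}B\nr F_{L^2(|z|\le2L)} .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:ric} we have the factorization
\[
\mathcal L-\lambda=\big(\tfrac i2(\partial_z+p)-\tfrac12z\big)\mathbf D .
\]
Exchanging the two factors and using \eqref{eq:ric} again, we find that $\chi=\mathbf D\psi$ solves
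\[
\partial_\tau\chi=\tfrac i2\chi''-\tfrac12z\chi'-\tfrac12\chi+i(p'-U)\chi+\mathbf DF .
\]
Here $\chi$ is smooth in $\tau$ with values in $H^1_{\rm loc}$, and the equation holds in $H^{-1}_{\rm loc}$. We pair it with $\vartheta^2\bar\chi$ and use $\partial_\tau\vartheta=-\frac1{10}z\vartheta'$:
\begin{align*}
\frac12\frac d{d\tau}Y^2={}&-\frac14Y^2+\frac25\int z\vartheta\vartheta'|\chi|^2-\int(\Im p')\vartheta^2|\chi|^2\\
&+\Im\int\vartheta\vartheta'\chi'\bar\chi-\Re\int F\,(\partial_z+p)(\vartheta^2\bar\chi).
\end{align*}
The second term on the right is nonpositive, and the third is $O(\varrho Y^2)$ by \eqref{eq:imp}. We have $\nr\chi_{H^1(|z|\le2L)}\les L^{1/2}B$. Hence the fourth term is $O(L^{-1/2}BY)$ and the fifth is $O(L^{1/2}B\nr F_{L^2})$. Young's inequality finishes the proof.
\end{proof}

\subsection{An ODE argument for sharp decay}
\begin{proposition}\label{prop:ODE}
Let $\sigma_0=10^{-3}$ and $B>0$. Suppose that $S\varphi=\frac i{2t}\Delta\varphi+f$ for $1\le t\le T$, and that
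\[
\nr{\br y^2\varphi}_\infty+t^{-1/2}\nr{\br y^2\nabla\varphi}_\infty+[t^{-1}\Delta S\varphi]_t+t^{1/20}[f]_t\le Bt^{\sigma_0} .
\]
Then $\nr{\br y^2(\varphi(t_1)-\varphi(t_2))}_\infty\les Bt_1^{-1/180}$ for all finite $1\le t_1\le t_2\le T$.
\end{proposition}
\begin{proof}
Take $B=1$, and put $\nu=\frac1{80}$, $N=t^{1/2+\nu}$ and $\ell=N/t$. For $a\in C_c^\infty(\R^3)$, let $a_N$ be the Fourier multiplier with symbol $a(\xi/N)$. We first show that
\begin{equation}\label{eq:packet}
\nr{\br y^2e^{is\Delta/2}a_Ng}_\infty\les_at^{3\nu}[g]_t\qquad(0\le s\le1/t).
\end{equation}
Each derivative of the symbol $e^{-is|\xi|^2/2}a(\xi/N)$ costs $O(N^{-1}+sN)=O(\ell)$. By Plancherel's theorem, the kernel $k$ satisfies $\nr{\br{y/\ell}^4k}_2\les N^{3/2}$. Since $t^{-1/2}\le\ell\le1$, we also have
\[
\int\br{(y-y')/\ell}^{-8}|g(y')|^2dy'\les\ell^3\br y^{-4}[g]_t^2 .
\]
As $(N\ell)^{3/2}=t^{3\nu}$, the Cauchy--Schwarz inequality gives \eqref{eq:packet}.

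Now fix $a$ equal to $1$ near the origin. For $j=1,2$ and $t\le t_j$, put
\[
G_j(t)=e^{i(1/t-1/t_j)\Delta/2}a_N\varphi(t).
\]
Then $SG_j=e^{i(1/t-1/t_j)\Delta/2}(a_Nf+a^1_N\varphi)$, where $a^1=-(\frac12+\nu)\xi\cdot\nabla a$ is supported in an annulus. Put $a^2=-|\xi|^{-2}a^1$ and $a^3=-|\xi|^{-2}a^2$. By the equation,
\[
a^1_N\varphi=N^{-2}a^2_N\Delta\varphi=-2it^{-2\nu}a^2_N(S\varphi-f)=-2it^{-4\nu}a^3_N(t^{-1}\Delta S\varphi)+2it^{-2\nu}a^2_Nf .
\]
Since $4\nu=\frac1{20}$, \eqref{eq:packet} gives $\nr{\br y^2SG_j}_\infty\les t^{-\nu+\sigma_0}$. At the final time $t=t_j$ we use
\[
\nr{\br y^2(1-a_N)\varphi}_\infty\les N^{-1}\nr{\br y^2\nabla\varphi}_\infty\le t_j^{-\nu+\sigma_0} .
\]
It follows that $\nr{\br y^2(\varphi(t_j)-G_j(t))}_\infty\les t^{-\nu+\sigma_0}$ for all $t\le t_j$.

Finally, for $t\le t_1$, the difference $G_2(t)-G_1(t)$ is the integral of $\frac i2\Delta e^{is\Delta/2}a_N\varphi(t)$ over an $s$-interval in $[0,1/t]$ of length at most $1/t_1$. By \eqref{eq:packet} it is $O(t_1^{-1}t^{1+5\nu+\sigma_0}\br y^{-2})$. We take $t=t_1^{1/2}$ and note that $(\nu-\sigma_0)/2>\frac1{180}$.
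\end{proof}

\subsection{Interpolation along the vector fields}\label{ss:int}
Let $\mathcal G=[\frac12,1]\times\mathrm{SO}(3)\times[-1,1]^3$. For $t\ge2$ and $y\in\R^3$, we lift a function $f$ to $\mathcal G$ by
\[
\tilde f_{t,y}(s,O,e)=f(st,Oy+e/t).
\]
Under this lift, $S$ becomes $s\partial_s$, $X_j$ becomes $s^{-1}\partial_{e_j}$, and $\Omega_{jk}$ becomes a generator of the simultaneous rotations of $O$ and $e$. These seven fields form a frame on $\mathcal G$ that does not depend on $(t,y)$. The map $y\mapsto Oy+e/t$ preserves measure and changes $\br y$ by a bounded factor. Integrating first in $y$, respectively in $e$, we obtain
\begin{equation}\label{eq:lift}
\int\nr{\tilde f_{t,y}}_{H^k(\mathcal G)}^2dy\simeq\sum_{|I|\le k}\int_{t/2}^t\nr{Z^If}_2^2\frac{ds}s,\qquad
\nr{\tilde f_{t,y}}_{H^k(\mathcal G)}\les t^{3/2}\sum_{|I|\le k}\sup_{[t/2,t]}\nr{Z^If}_2 .
\end{equation}
We can thus use the usual interpolation inequalities on the compact manifold with corners $\mathcal G$. The main one is the Gagliardo--Nirenberg inequality
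\begin{equation}\label{eq:GN}
\nr F_{W^{l,2k/l}(\mathcal G)}\les\nr F_{L^\infty(\mathcal G)}^{1-l/k}\nr F_{H^k(\mathcal G)}^{l/k}\qquad(0\le l\le k).
\end{equation}

\section{Commutation relations and structure of the equations}\label{s:comm}

\subsection{The Schr\"odinger equation}
\begin{lemma}\label{lem:comm}
For $Z^I=X^{I_1}\Omega^{I_2}S^j$ we have
\begin{equation}\label{eq:comm}
\Big(S+|I_1|+j+iV-\frac i{2t}\Delta\Big)Z^Iw=\mathcal R_I .
\end{equation}
Here $\mathcal R_I$ is a linear combination of terms $Z^{J'}w$ and $Z^JV\,Z^{J'}w$ with $|J'|<|I|$ and $|J|+|J'|\le|I|$. Moreover,
\begin{equation}\label{eq:cont}
\Omega^JSn=-t^{-1}\nabla\cdot m_J,
\end{equation}
where $m_J$ is a sum of terms $\Im(\overline{\Omega^{J_1}w}\,\nabla\Omega^{J_2}w)$ with $|J_1|+|J_2|=|J|$.
\end{lemma}
\begin{proof}
Apply $X^{I_1}\Omega^{I_2}(S+1)^j$ to \eqref{eq:w}, and use $(S+1)t^{-1}=t^{-1}S$ and $X^{I_1}S=(S+|I_1|)X^{I_1}$. This gives \eqref{eq:comm}. Equation \eqref{eq:w} also gives $Sn=-t^{-1}\nabla\cdot\Im(\bar w\nabla w)$, and \eqref{eq:cont} follows by taking Lie derivatives along the rotations.
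\end{proof}

\subsection{Bounds for the wave equation}
\begin{lemma}
For $|I|\le5$ and $|J|\le4$ we have
\begin{align}
|Z^IV^f|&\les\br{t\eta}^{-2},\label{eq:free}\\
\nr{Z^IV^d(t)}_\infty&\les\eps^2+(1+\tau)\sup_{s\le t}\nr{\br y^4Z^In(s)}_\infty,\label{eq:Vinf}\\
\nr{\Omega^JSV^d(t)}_2&\les t^{-1/2}\Big(\eps^2+\int_1^ts^{-3/2}\nr{m_J(s)}_2\,ds\Big).\label{eq:SV}
\end{align}
At top order,
\begin{equation}\label{eq:Vtop}
\sum_{|I|\le K+1}\nr{Z^IV(t)}_2\les1+t^{-1/2}\sum_{|I|\le K}\int_1^ts^{-1/2}\nr{\br yZ^In(s)}_2\,ds .
\end{equation}
\end{lemma}
\begin{proof}
Put $A_I=X^{I_1}\Omega^{I_2}(S+1)^jA$, and similarly for $A^f$ and $A^d$. Since $\Box(S+1)=(S+3)\Box$, we have
\[
Z^IV(t,y)=tA_I(t,ty),\qquad\Box A^f_I=0,\qquad \Box A^d_I=-\kappa t^{-3}(Z^In)(t,x/t).
\]
By Lemma~\ref{lem:loc}, the data of $A^f_I$ and $A^d_I$ at $t=1$ are $O(1)$ and $O(\eps^2)$ in $\Sigma^{15}$.

Any sphere meets $\{|v|\le R\}$ in a set of area $O(R^2)$. So if a sphere $\mathcal C$ has radius $R_0$ and distance $d$ from the origin, then $\int_{\mathcal C}\br v^{-4}d\sigma\les\min(1,R_0^2)\br d^{-2}$. Kirchhoff's formula for free waves now gives \eqref{eq:free}, and together with \eqref{eq:kir} it gives \eqref{eq:Vinf}.

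For $Z^I=\Omega^JS$, \eqref{eq:cont} shows that $\nr{\Box A^d_I}_{\dot H^{-1}}\le t^{-3/2}\nr{m_J}_2$. We also have $\nr{Z^IV^d}_{L^2_y}=t^{-1/2}\nr{A^d_I}_{L^2_x}$. Hence \eqref{eq:SV} is the energy estimate in $L^2\times\dot H^{-1}$.

Finally, the usual and the conformal energy inequalities on $\R^{1+3}$ (see \cite[Section~6.3]{Ho}) give
\[
\sum_{|I|\le1}\nr{Z^IF(t)}_{L^2_x}\les\nr{F(1)}_2+\nr{\br x\nabla_{t,x}F(1)}_2+\int_1^t\nr{(s+|x|)\Box F}_{L^2_x}ds .
\]
Applying this to $F=A_I$ with $|I|\le K$, we obtain \eqref{eq:Vtop}.
\end{proof}

\subsection{The wave equation in the variables $(t,y)$}
With $D=y\cdot\nabla_y$, the equation for $A^d$ reads
\[
(S-D-2)(S-D-1)V^d-\Delta V^d=-\kappa n .
\]
We use it in two forms. First, since $Df=\nabla\cdot(yf)-3f$, in $\{r<1\}$ we have
\begin{equation}\label{eq:ell}
\partial_j\big((\delta_{jk}-y_jy_k)\partial_kV^d\big)=H_0+\nabla\cdot H_1,\qquad|H_0|+|H_1|\les n+\sum_{j\le2}|S^jV^d| .
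\end{equation}
Second, $h=rV^d$ satisfies $(S-D-1)(S-D)h-\partial_r^2h-r^{-2}\Delta_\omega h=-\kappa rn$. Equivalently,
\begin{equation}\label{eq:Q}
Q:=(r^2-1)\partial_rh-2rSh,\qquad\partial_rQ=r^{-2}\Delta_\omega h-S^2h-Sh-\kappa rn .
\end{equation}

\section{Proof of the main a priori estimate}\label{s:BA}
In this section we assume \eqref{eq:BA}, and all estimates are for finite $t\in[1,T]$. Put
\[
\eps_1=\eps^{5/K}\mu^{1-5/K},\qquad\text{so that}\quad\eps\le\eps_1\le\eps^{1/2}.
\]
We will show that $\mu\les\eps_1$, which implies $\mu\les\eps$.

\subsection{Consequences of the bootstrap assumption}
\begin{lemma}\label{lem:top}
We have $\sum_{|I|\le K}\nr{Z^Iw}_2+\nr{\br y^8w}_2\les\mu t$.
\end{lemma}
\begin{proof}
Let $E(t)=1+\mu^{-1}\sup_{s\le t}\sum_{|I|\le K}\nr{Z^Iw(s)}_2$. By Lemma~\ref{lem:loc}, $E(2)\les1$. Let $t\ge2$. By \eqref{eq:BA} and \eqref{eq:Vinf},
\begin{equation}\label{eq:low}
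\nr{\tilde w_{t,y}}_{L^\infty(\mathcal G)}\les\mu t^\delta\br y^{-2},\qquad\nr{\tilde V_{t,y}}_{L^\infty(\mathcal G)}\les t^{3\delta}.
\end{equation}
By \eqref{eq:GN} we have $\nr{\tilde n}_{H^K}\les\nr{\tilde w}_{L^\infty}\nr{\tilde w}_{H^K}$. Hence, by \eqref{eq:lift},
\[
\int_{t/2}^t\nr{\br yZ^In}_2\frac{ds}s\les\mu^2t^\delta E(t)\qquad(|I|\le K).
\]
Summing over dyadic intervals in \eqref{eq:Vtop}, we obtain $\sum_{|I|\le K+1}\nr{Z^IV(t)}_2\les t^\delta E(t)$ for all $t\ge1$.

The gain of one derivative in this bound makes the energy estimate sublinear. Consider a term $Z^JV\,Z^{J'}w$ of $\mathcal R_I$ with $|I|\le K$, and put $a_1=|J|/(K+1)$ and $a_2=|J'|/K$. Since $|J'|\le K-1$ and $|J|+|J'|\le K$, we have $a_1+a_2\le1-4\delta$. By \eqref{eq:GN} and \eqref{eq:low}, the $L^2(\mathcal G)$ norm of the lift of this term is
\[
\les t^{3\delta(1-a_1)}\nr{\tilde V}_{H^{K+1}}^{a_1}\big(\mu t^\delta\br y^{-2}\big)^{1-a_2}\nr{\tilde w}_{H^K}^{a_2}.
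\]
The terms $Z^{J'}w$ obey the same bound with $a_1=0$. We take the $L^2_y$ norm, using H\"older's inequality, \eqref{eq:lift} and $\br y^{-2}\in L^2\cap L^\infty$. This gives
\[
\int_{t/2}^t\nr{\mathcal R_I}_2\frac{ds}s\les\mu t^{4\delta}E(t)^{1-4\delta}.
\]
Since $V$ is real and $|I_1|+j\ge0$, \eqref{eq:comm} implies $S\nr{Z^Iw}_2\le\nr{\mathcal R_I}_2$. Summing over dyadic intervals, we get $E\les t^{4\delta}E^{1-4\delta}$, that is, $E\les t$.

For the weight, use $\nr{\nabla F}_{L^2}\les\nr F_{L^2}^{7/8}\nr F_{H^8}^{1/8}$ on the unit cube, rescale it to cubes of side $1/t$, and sum by H\"older's inequality. Together with \eqref{eq:cont}, this gives
\[
S\nr{\br y^8w}_2\les\nr{\br y^7t^{-1}\nabla w}_2\les\nr{\br y^8w}_2^{7/8}(\mu t)^{1/8}.
\]
Integration in $t$ completes the proof.
\end{proof}

\begin{lemma}[Weak decay]\label{lem:weak}
We have
\begin{align}
\br y^2|Z^Iw|\les\eps_1t^{0+},\qquad|Z^IV^d|&\les\eps_1^2t^{0+}&&(|I|\le5),\label{eq:wk1}\\
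t^{-1/2}|\nabla Z^Iw|+t^{-1}|\Delta Z^Iw|&\les\eps_1t^{0+}\br y^{-2}&&(|I|\le4),\label{eq:wk2}\\
\nr{\Omega^JSV^d}_2&\les\eps_1^2t^{-1/2+}&&(|J|\le4).\label{eq:wk3}
\end{align}
\end{lemma}
\begin{proof}
Conservation of mass and Lemma~\ref{lem:top} give $\nr{\br y^4w}_2\les(\eps\mu t)^{1/2}$. By \eqref{eq:lift},
\[
\nr{\tilde w}_{L^2(\mathcal G)}\les(\eps\mu)^{1/2}t^2\br y^{-4},\qquad\nr{\tilde w}_{H^K(\mathcal G)}\les\mu t^{5/2}.
\]
Since $H^{K/2}(\mathcal G)\subset C^{K/4}(\mathcal G)$, it follows that $\nr{\tilde w}_{C^{K/4}}\les\eps^{1/4}\mu^{3/4}t^{9/4}\br y^{-2}$. Interpolating with \eqref{eq:low},
\[
\nr{\tilde w}_{C^5}\les\nr{\tilde w}_{C^0}^{1-20/K}\nr{\tilde w}_{C^{K/4}}^{20/K}\les\eps_1t^{\delta+45/K}\br y^{-2}.
\]
This is the first bound in \eqref{eq:wk1}, and the second follows from \eqref{eq:Vinf}.

The bound for $\Delta Z^Iw$ is read off from \eqref{eq:comm}. The bound for the gradient then follows from the interior estimate $|\nabla F(y)|\les t^{1/2}\sup|F|+t^{-1/2}\sup|\Delta F|$, where the suprema are over the ball of radius $t^{-1/2}$ about $y$. Finally, these bounds give $\nr{m_J}_2\les\eps_1^2t^{1/2+}$, so \eqref{eq:wk3} follows from \eqref{eq:SV}.
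\end{proof}

\subsection{Structure of the potential}
\begin{proposition}\label{prop:V}
There are real functions $\alpha,\beta,\Vr$, independent of $t$, with
\[
\nr{(\alpha,\beta)}_{C^2(\Sph)}+\nr\Vr_{C^{1/2}(\R^3)}\les\eps_1^2,
\]
such that $W=V-V_*$ satisfies
\begin{equation}\label{eq:W}
\sup_\omega\nr{W(t,r\omega)}_{L^2(|\eta|\le1/2;\,dr)}\les t^{-1/2+},\qquad\nr{W(t)}_{L^\infty(|\eta|\ge1/2)}\les t^{-1/6+}.
\end{equation}
If $T=\infty$, then \eqref{eq:Vlim} holds.
\end{proposition}
\begin{proof}
By the \emph{increment} of a quantity we mean the difference of its values at two times $t\le t'\le\min(2t,T)$. If the increments decay like a negative power of $t$, summation over dyadic intervals bounds the quantity uniformly. Its value at $T=\infty$ is then understood as a limit.

\smallskip\noindent\emph{Step 1: near the light cone.}
At $r=1$ we have $Q=-2SV^d$. By \eqref{eq:Q} and \eqref{eq:wk1},
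\begin{equation}\label{eq:Qb}
r^{-2}|Q|+r^{-1}|\partial_rQ|\les\eps_1^2t^{0+}\qquad(r\ge\tfrac12).
\end{equation}
Fix $\omega$. In this step all norms are taken in $r$ over $\{|\eta|\le\frac12\}$. By \eqref{eq:wk3} and the Sobolev inequality on $\Sph$, we have $\nr{Sh}_{L^2}\les\eps_1^2t^{-1/2+}$.

Let $h^\circ$ be the solution of $(r^2-1)\partial_rh^\circ=Q$ in $\{0<|\eta|\le\frac12\}$ that agrees with $h$ at $\eta=\pm\frac12$. The function $Q/(r+1)$ is Lipschitz. Therefore
\[
h^\circ=\beta_t\log|\eta|+\alpha_t\sgn\eta+g_t(\eta),\qquad\beta_t=\tfrac12Q|_{r=1}=-SV^d(t,\omega),
\]
where $|\alpha_t|+|\beta_t|+\nr{g_t}_{W^{1,\infty}}\les\eps_1^2t^{0+}$. Since $\partial_r(h-h^\circ)=2rSh/(r^2-1)$, Hardy's inequality
\[
\Big\Vert\int_\eta^{1/2}F(s)\frac{ds}s\Big\Vert_{L^2(0,1/2)}\le2\nr F_{L^2(0,1/2)}
\]
gives $\nr{h-h^\circ}_{L^2}\les\eps_1^2t^{-1/2+}$. So the increments of $h$ and of $h^\circ$ are $O(\eps_1^2t^{-1/2+})$ in $L^2$.

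The functions $1$, $\log|\eta|$ and $\sgn\eta$ are linearly independent in $L^2(-1,1)$. By rescaling from $[-\ell,\ell]$, any $F=c_1\log|\eta|+c_2\sgn\eta+g$ thus satisfies
\[
|c_1|+|c_2|\les\ell^{-1/2}\nr F_{L^2}+\ell\nr{g'}_{L^\infty}\qquad(0<\ell\le\tfrac12).
\]
Take $\ell=\frac12t^{-1/3}$. The increments of $\alpha_t$ and $\beta_t$, and hence that of $g_t$ in $L^2$, are $O(\eps_1^2t^{-1/3+})$. By interpolation with the Lipschitz bound, the increment of $g_t$ is $O(\eps_1^2t^{-2/9+})$ in $L^\infty$ and $O(\eps_1^2t^{-1/9+})$ in $C^{1/2}$.

The construction is linear in $h$ and commutes with rotations. By Lemma~\ref{lem:weak}, all these bounds also hold after applying $\Omega^J$ with $|J|\le2$.

\smallskip\noindent\emph{Step 2: away from the light cone.}
We claim that $\nr{V^d}_{C^{3/4}(|\eta|\ge1/4)}\les\eps_1^2t^{0+}$. For $r\ge\frac54$, the gradient of $V^d$ is bounded by means of \eqref{eq:Q}, \eqref{eq:Qb} and \eqref{eq:wk1}. Equation \eqref{eq:ell} is uniformly elliptic in $\{r<\frac78\}$. For $r\le\frac34$, the claim therefore follows from the interior $W^{1,12}$ estimate and Morrey's inequality.

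By \eqref{eq:wk3}, the increment of $V^d$ is $O(\eps_1^2t^{-1/2+})$ in $L^2(\R^3)$. On $\{|\eta|\ge\frac14\}$ we use $\nr F_{L^\infty}\les\ell^{-3/2}\nr F_{L^2}+\ell^{3/4}\nr F_{C^{3/4}}$ with $\ell=t^{-2/9}$. On this set the increment is thus $O(\eps_1^2t^{-1/6+})$ in $L^\infty$, and $O(\eps_1^2t^{-1/18+})$ in $C^{1/2}$.

\smallskip\noindent\emph{Step 3: conclusion.}
Put
\[
\alpha=\alpha_T,\qquad\beta=\beta_T,\qquad V_*=\zeta r^{-1}h^\circ(T)+(1-\zeta)V^d(T),\qquad\Vr=V_*-\zeta U(\eta).
\]
The functions $\eta\log|\eta|$ and $|\eta|$ are locally $C^{1/2}$, so Steps 1 and 2 give the asserted bounds for $\alpha$, $\beta$ and $\Vr$. With \eqref{eq:free} they also give \eqref{eq:W}.

Let $T=\infty$. Then $V^d(t)$ converges in $L^2$ and $\nr{V^f}_2\les t^{-1/2}$, and by \eqref{eq:W} the limit of $V(t)$ is $V_*$. Moreover, $SV^d(t,\omega)=-\beta(\omega)+O(t^{-1/3+})$. This proves \eqref{eq:Vlim}.
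\end{proof}

\subsection{Decay of the covariant derivative}
From now on $\alpha,\beta,\Vr$ are those of Proposition~\ref{prop:V}. Recall that $L=t^{1/10}$.

\begin{lemma}\label{lem:D}
We have
\[
\sup_\omega\big\Vert\zeta\,(t^{-1/2}\partial_rw-\zeta pw)\big\Vert_{L^2(|z|\le L;\,dz)}\les\eps_1t^{-1/20+}.
\]
\end{lemma}
\begin{proof}
Let $t_0=8^{5/2}$. For $t\le t_0$ the claim follows from Lemma~\ref{lem:weak}. For $t\ge t_0$ we have $\zeta=1$ on $\{|z|\le2L\}$. Fix $\omega$ and put
\[
\psi(\tau,z)=e^{-i\beta\tau^2/4+i\tau\Vr(\omega)}\,w\big(t,(1+z/\sqrt t)\omega\big).
\]
In the variables $(\tau,z)$ we have $S=\partial_\tau+\frac12z\partial_z$ and $U(\eta)=U(z)-\frac12\beta\tau$. By \eqref{eq:w}, the function $F=(\partial_\tau-\mathcal L)\psi$ therefore satisfies
\[
|F|=\Big|\frac1{2t}\Big(\frac2r\partial_rw+\frac1{r^2}\Delta_\omega w\Big)-\big(\Vr(y)-\Vr(\omega)+W\big)w\Big| .
\]
On $\{|z|\le2L\}$ we have $|\Vr(y)-\Vr(\omega)|\les L^{1/2}t^{-1/4}$, and $\nr W_{L^2(dz)}\les t^{-1/4+}$ by \eqref{eq:W}. Lemma~\ref{lem:weak} then gives
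\[
\nr F_{L^2(|z|\le2L)}\les\eps_1Lt^{-1/4+},\qquad|\psi|+|\psi'|+|\psi''|\les\eps_1t^{0+},
\]
where we used $\partial_r^2=\Delta-\frac2r\partial_r-r^{-2}\Delta_\omega$ for the last term. By Proposition~\ref{prop:en},
\[
\frac d{d\tau}Y^2+\frac14Y^2\les\eps_1^2\big(L^{-1}t^{0+}+L^{3/2}t^{-1/4+}\big)\les\eps_1^2t^{-1/10+}.
\]
Since $Y\les\eps_1$ at $t=t_0$, we conclude that $Y^2\les\eps_1^2t^{-1/10+}$.
\end{proof}

\subsection{Improving the decay estimate}
The function $\Vr$ is only H\"older continuous, so we replace $\Gamma_0$ by
\[
\Gamma=\zeta\Lambda-i\Theta,\qquad\Theta=\tau\,e^{t^{-1/2}\Delta}\Vr .
\]
The heat operator mollifies at the scale $t^{-1/4}$, and $\Vr\in C^{1/2}$. Hence, for $j=0,1$,
\begin{equation}\label{eq:Theta}
|\Theta-\tau\Vr|+|S\Theta-\Vr|\les t^{-1/8+},\qquad t^{-1/2}|\nabla S^j\Theta|+t^{-1}|\Delta S^j\Theta|\les t^{-3/8+}.
\end{equation}
By \eqref{eq:mod}, and since $\gamma=O(\eps_1^2)$ is small, we have $|e^{\pm\Gamma}|\les t^\delta$.

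We now compute the connection $d\Gamma$. We have $t^{-1/2}\partial_r\Lambda=p$ and $S\Lambda=\lambda+\frac i2\beta\tau+\frac12zp$. By \eqref{eq:pmore}, the functions $\Lambda$, $S\Lambda$ and their first two angular derivatives are $O(1+\tau^2)$ on the support of $\zeta$. Therefore
\begin{equation}\label{eq:dG}
\begin{gathered}
t^{-1/2}\nabla\Gamma=\zeta p\,\omega+O(t^{-3/8+}),\qquad t^{-1}\Delta\Gamma=\zeta p'+O(t^{-3/8+}),\\
S\Gamma=\zeta\big(\lambda+\tfrac i2\beta\tau+\tfrac12zp\big)-i\Vr+O(t^{-1/8+}),\\
t^{-1/2}|\nabla S\Gamma|\les1,\qquad t^{-1}\Delta S\Gamma=\tfrac12\zeta\,(zp)''+O(1).
\end{gathered}
\end{equation}

Put $\varphi=e^{-\Gamma}w$, so that $S\varphi=e^{-\Gamma}(Sw-wS\Gamma)$. We apply the Leibniz rule, together with \eqref{eq:dG} and Lemma~\ref{lem:weak}. The only singular factors are $\zeta p'$ and $\zeta(zp)''$. They occur linearly, and are controlled by \eqref{eq:pmore} and \eqref{eq:shell}. We obtain
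\begin{equation}\label{eq:phi}
\nr{\br y^2\varphi}_\infty+t^{-1/2}\nr{\br y^2\nabla\varphi}_\infty+[t^{-1}\Delta S\varphi]_t\les\eps_1t^{0+}.
\end{equation}
By \eqref{eq:w}, $\varphi$ solves $S\varphi=\frac i{2t}\Delta\varphi+f$ with
\[
f=\mathcal E\varphi+\frac it\nabla\Gamma\cdot\nabla\varphi,\qquad
\mathcal E=\frac i{2t}(\Delta\Gamma+\nabla\Gamma\cdot\nabla\Gamma)-S\Gamma-iV .
\]

\begin{lemma}\label{lem:f}
We have $[f]_t\les\eps_1t^{-1/20+}$.
\end{lemma}
\begin{proof}
On the support of $\zeta^2-\zeta$ we have $|z|\ge\sqrt t/4$, so $(\zeta^2-\zeta)p^2=O(t^{-3/4})$. By \eqref{eq:dG},
\[
\mathcal E=\zeta\big(\tfrac i2(p'+p^2)-\tfrac12zp-\lambda-\tfrac i2\beta\tau\big)+i\Vr-iV+O(t^{-1/8+}).
\]
By \eqref{eq:ric}, the expression in parentheses equals $iU(z)-\frac i2\beta\tau=iU(\eta)$. Thus $\mathcal E=-iW+O(t^{-1/8+})$. By \eqref{eq:W}, \eqref{eq:shell} and \eqref{eq:phi}, it follows that $[\mathcal E\varphi]_t\les\eps_1t^{-1/8+}$.

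For the other term, \eqref{eq:dG} gives
\[
t^{-1}\nabla\Gamma\cdot\nabla\varphi=\zeta p\,e^{-\Gamma}\big(t^{-1/2}\partial_rw-\zeta pw\big)+O(\eps_1t^{-3/8+}\br y^{-2}).
\]
In $\{|z|\le L\}$ we apply Lemma~\ref{lem:D} and \eqref{eq:shell}. In $\{|z|\ge L\}$ we use $|p|\les L^{-3/4}=t^{-3/40}$ and Lemma~\ref{lem:weak}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By \eqref{eq:phi} and Lemma~\ref{lem:f}, Proposition~\ref{prop:ODE} applies with $B\les\eps_1$. Hence
\begin{equation}\label{eq:cauchy}
\nr{\br y^2(\varphi(t_1)-\varphi(t_2))}_\infty\les\eps_1t_1^{-1/180}\qquad(1\le t_1\le t_2\le T).
\end{equation}
Taking $t_1=1$ gives $|\varphi|\les\eps_1\br y^{-2}$, and so $|w|\les\eps_1t^\delta\br y^{-2}$. This means that $\mu\les\eps_1=\eps^{5/K}\mu^{1-5/K}$. Therefore $\mu\les\eps$ and $\eps_1\les\eps$.

Now let $T=\infty$. Proposition~\ref{prop:V} gives \eqref{eq:Vlim} and the first bound in \eqref{eq:sizes}. By \eqref{eq:cauchy}, $\varphi(t)$ converges to a function $b$ with $|b|\les\eps\br y^{-2}$. By \eqref{eq:phi} and \eqref{eq:cauchy},
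\[
|b(y)-b(y')|\les\eps\big(t^{-1/180}+t|y-y'|\big)\qquad\text{for all }t\ge1 .
\]
For $|y-y'|\le1$ we take $t=|y-y'|^{-1/2}$, which gives the H\"older bound in \eqref{eq:sizes}. Finally,
\[
w-e^{\Gamma_0}b=e^\Gamma(\varphi-b)+(e^\Gamma-e^{\Gamma_0})b=O\big(\eps\,t^{-1/180+}\br y^{-2}\big)
\]
by \eqref{eq:cauchy} and \eqref{eq:Theta}. This implies \eqref{eq:asy}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} J.~Aguilar and J.-M.~Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971).
\bibitem{Ak} T.~Akahori, \emph{Global solutions of the wave--Schr\"odinger system with rough data}, Commun. Pure Appl. Anal. 4 (2005).
\bibitem{Ba} A.~Bachelot, \emph{Probl\`eme de Cauchy pour des syst\`emes hyperboliques semi-lin\'eaires}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).
\bibitem{BG} F.~Bernicot and P.~Germain, \emph{Bilinear dispersive estimates via space time resonances, dimensions two and three}, Arch. Ration. Mech. Anal. 214 (2014).
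\bibitem{Bo} V.~Borges, \emph{Modified scattering and asymptotic completeness for a massive Dirac-wave system in dimension three}, arXiv:2611.18854.
\bibitem{CO} M.~Chae and S.-J.~Oh, \emph{Small data global existence and decay for relativistic Chern--Simons equations}, arXiv:1512.03039.
\bibitem{CL} X.~Chen and H.~Lindblad, \emph{Asymptotics and scattering for wave Klein--Gordon systems}, Comm. Partial Differential Equations 48 (2023).
\bibitem{DFX} J.-M.~Delort, D.~Fang and R.~Xue, \emph{Global existence of small solutions for quadratic quasilinear Klein--Gordon systems in two space dimensions}, J. Funct. Anal. 211 (2004).
\bibitem{GV1} J.~Ginibre and G.~Velo, \emph{Long range scattering and modified wave operators for the Wave--Schr\"odinger system}, Ann. Henri Poincar\'e 3 (2002).
\bibitem{GV2} J.~Ginibre and G.~Velo, \emph{Long range scattering and modified wave operators for the Wave--Schr\"odinger system II}, Ann. Henri Poincar\'e 4 (2003).
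\bibitem{GV3} J.~Ginibre and G.~Velo, \emph{Long range scattering and modified wave operators for the Wave--Schr\"odinger system III}, arXiv:math/0503551.
\bibitem{GV4} J.~Ginibre and G.~Velo, \emph{Long range scattering for the Wave--Schr\"odinger system with large wave data and small Schr\"odinger data}, Hokkaido Math. J. 35 (2006).
\bibitem{HPS} Z.~Hani, F.~Pusateri and J.~Shatah, \emph{Scattering for the Zakharov system in 3 dimensions}, Comm. Math. Phys. 322 (2013).
\bibitem{HN} N.~Hayashi and P.~I.~Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998).
\bibitem{Ho} L.~H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.
\bibitem{IT} M.~Ifrim and D.~Tataru, \emph{Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity 28 (2015).
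\bibitem{IP} A.~D.~Ionescu and B.~Pausader, \emph{On the global regularity for a wave-Klein--Gordon coupled system}, Acta Math. Sin. (Engl. Ser.) 35 (2019).
\bibitem{KMSU} N.~Kita, S.~Masaki, J.~Segata and K.~Uriya, \emph{Polynomial deceleration for a system of cubic nonlinear Schr\"odinger equations in one space dimension}, Nonlinear Anal. 230 (2023).
\bibitem{KS} S.~Klainerman and T.~C.~Sideris, \emph{On almost global existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{LS} H.~Lindblad and A.~Soffer, \emph{A remark on asymptotic completeness for the critical nonlinear Klein--Gordon equation}, Lett. Math. Phys. 73 (2005).
\bibitem{OP} S.-J.~Oh and F.~Pusateri, \emph{Decay and scattering for the Chern--Simons--Schr\"odinger equations}, Int. Math. Res. Not. (2015).
\bibitem{Sh} A.~Shimomura, \emph{Modified wave operators for the coupled Wave--Schr\"odinger equations in three space dimensions}, Discrete Contin. Dyn. Syst. 9 (2003).
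\end{thebibliography}
\end{document}
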